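\documentclass{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\GG}{\mathbb{G}}
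\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The cubic Shimura lift to $\PGL_3$]{The cubic Shimura lift to $\PGL_3$ and the conjecture of Bump, Friedberg and Ginzburg}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bump, Friedberg and Ginzburg conjectured in 2001 that a cuspidal representation $\pi$ of $\PGL_3$ is a Shimura lift from the cubic cover of $\SL_3$ exactly when its period against the minimal representation of $\SO_8$ is non-zero. Starting from the fundamental lemma of Friedberg and Offen, we settle this conjecture over every number field containing the cube roots of unity, without any local hypothesis. The period is non-zero if and only if $\pi$ is the lift of a cuspidal representation that is generic for the standard Whittaker character. Hence $\pi$ is a lift if and only if some cubic twist of $\pi$ has a non-zero period. The twist cannot be omitted: we construct infinitely many lifts whose period vanishes.
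\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A recurring theme in the theory of automorphic forms is that the image of a functorial lift can be recognized by the non-vanishing of a period. For covering groups few instances are known. The oldest is the Shimura correspondence from the double cover of $\SL_2$ to $\PGL_2$, which was studied from this angle by Waldspurger \cite{Wa} and, through a relative trace formula, by Jacquet \cite{Ja}. The cubic cover of $\SL_2$ was treated by Ginzburg--Rallis--Soudry \cite{GRS1} and by Mao--Rallis \cite{MR}.

This article deals with the cubic cover of $\SL_3$. Let $F$ be a number field containing the cube roots of unity, let $\A$ be its ring of adeles, and let $\psi$ be a non-trivial character of $F\backslash\A$. Let $G=\PGL_3$ and let $G'(\A)$ be the cubic cover of $\SL_3(\A)$. At almost every place the spherical Hecke algebras of the two groups are isomorphic (\emph{cf.} \S\ref{sscover}). A cuspidal representation $\pi$ of $G(\A)$ is the \emph{Shimura lift} of a genuine cuspidal representation $\pi'$ of $G'(\A)$ if their Hecke eigenvalues correspond at almost every place. We call $\pi'$ \emph{$\psi$-generic} if it has a non-zero Fourier coefficient for the character $n\mapsto\psi(n_{12}+n_{23})$ of the upper unipotent subgroup.

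The adjoint representation embeds $G$ in the split group $\SO_8$. Let $\Theta$ be the automorphic minimal representation of $\SO_8(\A)$. We say that $\pi$ is \emph{distinguished} if
$$\int_{G(F)\backslash G(\A)}\varphi(g)\,\theta(\Ad g)\,dg\neq0\quad\text{for some }\varphi\in\pi,\ \theta\in\Theta .$$

\begin{conjecture}[Bump--Friedberg--Ginzburg \cite{BFG}, \emph{cf.} {\cite[Conjecture 1.1]{FO1}}]\label{conj}
A cuspidal representation of $G(\A)$ is a Shimura lift if and only if it is distinguished.
\end{conjecture}

We prove that one implication is true, and that the other is true up to a twist but false as stated.

\begin{theorem}\label{thmmain}
A cuspidal representation of $G(\A)$ is distinguished if and only if it is the Shimura lift of a $\psi$-generic genuine cuspidal representation of $G'(\A)$.
\end{theorem}

\begin{corollary}\label{cormain}
A cuspidal representation $\pi$ of $G(\A)$ is a Shimura lift if and only if $\pi\otimes\chi$ is distinguished for some Hecke character $\chi$ with $\chi^3=1$.
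\end{corollary}

\begin{theorem}\label{thmcounter}
For every $F$, infinitely many cuspidal representations of $G(\A)$ are Shimura lifts without being distinguished.
\end{theorem}

The situation is thus parallel to that of \cite{Wa}, where the image of the classical correspondence is described by the non-vanishing of the central $L$-value of some quadratic twist.

Friedberg and Offen set up a comparison of relative trace formulas for Conjecture \ref{conj}. They proved the fundamental lemma for the unit element in \cite{FO1}, and for the whole spherical Hecke algebra in the preprint \cite{FO2}. We rely on the latter result, which is recalled as Theorem \ref{thmFO}. What remains is to treat the ramified and archimedean places and the two spectral sides. We do not establish a general smooth transfer. At the bad places we only use functions supported on the regular orbits, whose transfer is immediate, and we show that these suffice. There are three steps.
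\begin{itemize}
\item (\emph{cf.} Propositions \ref{propcover} and \ref{propweil}) On both sides, the local distribution attached to a representation cannot vanish on the regular orbits.
\item (\emph{cf.} Proposition \ref{propdecay}) A Hecke operator that does not kill $\pi$ makes the theta functions rapidly decreasing on $G$. So no period of an Eisenstein series has to be regularized.
\item (\emph{cf.} Proposition \ref{propfinite}) Only finitely many $\pi'$ unramified outside a given finite set lift to $\pi$. This is needed because an infinite sum of Bessel distributions might vanish on the regular orbits.
\end{itemize}
Theorem \ref{thmmain} and Corollary \ref{cormain} are deduced in \S\ref{ssproof}. In Section \ref{seccounter} we prove Theorem \ref{thmcounter}. The set of Shimura lifts is stable under cubic twists, whereas a depth zero supercuspidal component of a distinguished representation satisfies a condition, at an element of order three, that a cubic twist can destroy.

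Some words on earlier work are in order. To our knowledge neither implication of Conjecture \ref{conj} was known. The global correspondence of Flicker--Kazhdan \cite{FK} for covers of $\GL_r$ has local hypotheses and does not involve periods. We do not address the separate question of whether every $\pi'$ has a lift. The non-vanishing of Bessel distributions on the open cell is known for linear groups by the methods of Shalika \cite{Sh} and of Aizenbud, Gourevitch, Kemarsky and Sayag \cite{AGK,AGS}. Our Lemma \ref{lemsymbol} extends this to the Weil representation, on which $G$ does not act geometrically, by means of compact subgroups as in Howe \cite{Ho} and Rodier \cite{Ro}. Central or Hecke operators are used to remove unwanted growth or spectrum in \cite{KR,LV}, and the separation of atoms in \S\ref{ssproof} goes back to Langlands \cite{La}. A finite field analogue of the period already appears in \cite{BFG}, and we claim no novelty for Lemma \ref{lemfinite}. The descent in \S\ref{ssdescent} adapts arguments of Moy--Prasad \cite{MP}, Pan \cite{Pa} and Loke--Ma--Savin \cite{LMS} to the pair $(\PGL_3,\SL_2)$, which is not a dual pair.

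\section{Preliminaries}

\subsection{Notation}

Fix a primitive cube root of unity $\rho\in F$. Every archimedean place of $F$ is complex. At a finite place we write $\fo,\fp,\varpi,q$ for the ring of integers, its maximal ideal, a uniformizer and the order of the residue field. We put $[H]=H(F)\backslash H(\A)$ and denote right translation by $R$. Cuspidal representations are irreducible and unitary.

Let $B=TN$ be the upper triangular Borel subgroup of $G$ and $B^-$ the opposite one. We also view $N$ as a subgroup of $G'$, and put $\psi(n)=\psi(n_{12}+n_{23})$. In $\g=\mathfrak{sl}_3$ let $e_1=E_{12}$, $e_2=E_{23}$, $e_3=E_{13}$. Let $\alpha_1,\alpha_2,\alpha_3$ be their roots and $f_1,f_2,f_3$ their transposes. The diagonal subalgebra $\mathfrak t$ has the basis
$$e_0=\diag(1,\rho,\rho^2),\qquad f_0=\tfrac13\diag(1,\rho^2,\rho).$$
For $0\le i,j\le 3$ we have $\tr(e_ie_j)=\tr(f_if_j)=0$ and $\tr(e_if_j)=\delta_{ij}$. The numbers $A_i=\alpha_i(e_0)$ satisfy
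\begin{equation}\label{eqA}
\alpha_i(f_0)=A_i^{-1},\qquad A_3=A_1+A_2,\qquad A_3^2=A_1A_2,\qquad A_1^2=-A_2A_3 .
\end{equation}

The letter $S$ denotes a finite set of places containing the archimedean places, those dividing $6$, and those where the conductor of $\psi$ is not $\fo$.

\subsection{The cubic cover}\label{sscover}

Let $(\cdot,\cdot)$ be the cubic Hilbert symbol, so that $(a,a)=(a,-1)=1$. We realize the cubic cover of $\SL_r$ inside the cover of $\GL_r$ given by the block-compatible cocycle of \cite{BLS}, with its section $\s$. For diagonal matrices,
\begin{equation}\label{eqcocycle}
\s(t)\s(t')=\s(tt')\prod_{i<j}(t_i,t'_j).
\end{equation}
The product of the local sections splits the adelic cover over $\GL_r(F)$.

For $v\notin S$ let $K_v=G(\fo)$ and let $K'_v$ be the lift of $\SL_3(\fo)$. Let $\HH_v$ and $\HH'_v$ be the spherical Hecke algebras, the latter made of anti-genuine functions. A superscript $S$ denotes the restricted product over $v\notin S$. Consider the cocharacters
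$$y_1=(2,-1,-1),\qquad y_2=(-1,2,-1),\qquad y_3=(-1,-1,2).$$
The elements $\s(y_i(\varpi))$ are central in the cover of the torus. An irreducible unramified genuine representation is a subquotient of a normalized principal series, and is determined by the unordered triple $(z_1,z_2,z_3)$ of scalars by which these elements act on the inducing representation. It corresponds to the representation of $G(F_v)$ with Satake parameter $\diag(z_1,z_2,z_3)$ under the isomorphism $\Sh:\HH_v\to\HH'_v$ of \cite[\S3]{FO2}. Explicitly, $\Sh$ sends the characteristic function of $K_v\lambda(\varpi)K_v$ to a positive multiple of the function that is supported on the double coset of $\s((\sum\lambda_iy_i)(\varpi))$ and equals $1$ at this element. As $\s$ is multiplicative on monomial matrices with entries in $\pm\varpi^{\ZZ}$, the map $\Sh$ respects the involutions $f^*(g)=\overline{f(g^{-1})}$.

\begin{lemma}\label{lemtwist}
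Let $\pi$ be a Shimura lift. Then so is $\pi\otimes\chi$ for every Hecke character with $\chi^3=1$. At least one of these twists is the lift of a $\psi$-generic representation.
\end{lemma}

\begin{proof}
Let $\pi'$ lift to $\pi$ and let $t\in\GL_3(F)$ be diagonal. Conjugation by $t$ carries $\pi'$ to a cuspidal representation $\pi'^{\,t}$, and it preserves almost every $K'_v$. By \eqref{eqcocycle} the commutator of $\s(t)$ and $\s(y_i(\varpi))$ is $(\det t,\varpi)$ for each $i$. So $\pi'^{\,t}$ lifts to $\pi\otimes(\det t,\cdot)^{\pm1}$, with a fixed sign. By Kummer theory every $\chi$ arises in this way. Finally, the usual Fourier expansion of a cusp form shows that $\pi'$ has a non-zero coefficient for some character $\psi(an_{12}+bn_{23})$ with $a,b\in F^\times$. Hence some $\pi'^{\,t}$ is $\psi$-generic.
\end{proof}

\subsection{The minimal representation}\label{ssweil}

Let $V$ be $\g$ with the trace form, so that $G\subset\SO(V)$. Let $W=F^2$ with the symplectic form $w\wedge w'$, and let $\WW=V\otimes W$ with the product form $\langle\cdot,\cdot\rangle$. The spans $V^+$ of the $e_i$ and $V^-$ of the $f_i$ are isotropic, and they are stable under $B$ and $B^-$ respectively. Put $X=V^-\otimes W$ and identify its dual with $V^+\otimes W$. We use the coordinates
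$$x=\sum_{i=0}^3f_i\otimes x_i\in X,\qquad \xi=\sum_{i=0}^3e_i\otimes\xi_i\in V^+\otimes W,\qquad p_{ij}=x_i\wedge x_j .$$
The functions $p_{ij}$ are $\SL_2$-invariant, and $p_{01}p_{23}-p_{02}p_{13}+p_{03}p_{12}=0$. Let $\pr:\WW\to X$ be the projection. The group $B$ acts on $X=\WW/(V^+\otimes W)$, and the non-zero components of $\delta x=\pr(e_ix)$ are
\begin{equation}\label{eqfields}
e_1:\ \delta x_0=A_1x_1,\ \delta x_2=-x_3;\qquad e_2:\ \delta x_0=A_2x_2,\ \delta x_1=x_3;\qquad e_3:\ \delta x_0=A_3x_3 .
\end{equation}

Let $\omega$ be the Weil representation of $\SO(V)\times\SL_2$ on $\cS(X)$, normalized as in \cite{FO1,FO2}, and let $\psi_0$ be its additive character. (The four coordinate vectors in these papers are, up to scalars, our $x_3,x_2,x_1,x_0$, and their $\rho$ is our $\rho^2$.) At one complex place let $\Omega$ be the holomorphic Casimir operator of $\SL_2$, normalized to act by $s^2-1$ on the normalized induction of $|\cdot|^s$. For $\phi\in\cS(X(\A))$ put
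$$\theta_\phi(g)=\int_{[\SL_2]}\ \sum_{x\in X(F)}\omega(g,h)\big(1-\tfrac18\Omega\big)\phi(x)\,dh,\qquad g\in\SO(V)(\A).$$
This is the regularization of \cite{KR}. In the model $\cS(V(\A))$ the operator kills the term of the theta series indexed by $0$, which has $s=3$, so the integrand is rapidly decreasing. The operator acts as the identity on the trivial representation.

The functions $\theta_\phi$ have uniform moderate growth and form the space $\Theta$ (\emph{cf.} \cite[Theorem 6.9]{GRS2}, \cite[\S3.4]{FO1}). For $v\notin S$ the component $\Theta_v$ is the irreducible unramified representation with Satake exponent $(2,1,1,0)$. Using rational similitudes of $W$, one sees that $\Theta$ does not depend on $\psi_0$. In particular it is stable under complex conjugation.

\subsection{Regular orbital integrals}

Let $X^{\reg}=\{p_{13}p_{23}\neq0\}$. Let $x(a,b)$ be the point with $x_0=0$, $x_1=(b,0)$, $x_2=(a,0)$, $x_3=(0,1)$. The group $\SL_2$ acts freely on $X^{\reg}$, and $p_{13},p_{23},p_{03},p_{12},p_{01}$ are coordinates on the quotient. By \eqref{eqfields} and $A_1\ne A_2$, the group $N$ fixes the first two and acts simply transitively on the last three. So acting on the points $x(a,b)$ gives an isomorphism
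\begin{equation}\label{eqproduct}
N\times\SL_2\times\GL_1^2\simeq X^{\reg}.
\end{equation}
Likewise the open Bruhat cell of $\SL_3$ is the product of $N\times N$ with the set of matrices
$$\gamma(c,d)=\begin{pmatrix}&&d^{-1}\\&-c^{-1}d&\\c&&\end{pmatrix}.$$
At a place $v$, for $\phi\in\cS(X(F_v))$ and an anti-genuine test function $f'$, put
\begin{align*}
O(a,b;\phi)&=\int_{N\times\SL_2}\omega(n,h)\phi(x(a,b))\,\psi(n)\,dn\,dh,\\
O'(c,d;f')&=\int_{N\times N}f'(n_1^{-1}\s(\gamma(c,d))n_2)\,\psi(n_1^{-1}n_2)\,dn_1\,dn_2 .
\end{align*}
We say that $\phi$ and $f'$ \emph{match} if for all $a,b\in F_v^\times$,
$$O(a,b;\phi)=(d,c)\,O'(c,d;f'),\qquad\text{where } c=-54a,\ d=54b.$$
Outside $S$ the groups of integral points have volume one, and the measures in $S$ are chosen to give the global ones. Let $\phi_v^\circ$ be the characteristic function of $X(\fo)$.

\begin{theorem}[Friedberg--Offen {\cite[Theorem 3.1(1)]{FO2}}]\label{thmFO}
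For $v\notin S$ and $h\in\HH_v$, the functions $\omega(h)\phi_v^\circ$ and $\Sh(h)$ match.
\end{theorem}

Call a local test function \emph{regular} if it has compact support in $X^{\reg}$, or above the open cell. By the two product decompositions, the orbital integrals of regular functions are on each side exactly the elements of $C_c^\infty(F_v^\times\times F_v^\times)$. So every regular function on one side matches a regular function on the other.

Globally we put
$$\cW(\varphi)=\int_{[N]}\varphi(n)\psi(n)\,dn,\qquad \cW'(\varphi')=\int_{[N]}\varphi'(n)\psi(n)^{-1}dn$$
for functions on $[G]$ and $[G']$. For an anti-genuine $f'\in C_c^\infty(G'(\A))$ we put
$$P_{f'}(g)=\int_{[N]}\sum_{\gamma\in\SL_3(F)}f'(g^{-1}\gamma n)\psi(n)\,dn .$$
This is a smooth genuine function of compact support on $[G']$. The map $f'\mapsto P_{f'}$ intertwines left translation with $R$, and
\begin{equation}\label{eqpoincare}
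\langle\varphi',P_{f'}\rangle=\cW'(R(f'^*)\varphi').
\end{equation}
Test functions at the places in $S$ are always extended outside $S$ by the $\phi_v^\circ$, or by the units of the $\HH'_v$.

\begin{corollary}\label{corgeom}
Let $\phi=\otimes_{v\in S}\phi_v$ and $f'=\otimes_{v\in S}f'_v$, where $\phi_v$ and $f'_v$ are regular and match. Then
$$\cW(R(h)\theta_\phi)=\cW'(R(\Sh h)P_{f'})\qquad\text{for all }h\in\HH^S .$$
\end{corollary}

\begin{proof}
We may assume that $h$ is factorizable. Only regular rational orbits contribute. They are closed and have trivial stabilizers, and finitely many of them meet the supports. The two sides therefore unfold to $\sum_{a,b\in F^\times}\prod_vO(a,b;\cdot)$ and $\sum_{c,d\in F^\times}\prod_vO'(c,d;\cdot)$. The operator $1-\Omega/8$ disappears because $O$ is $\SL_2$-invariant. Now apply Theorem \ref{thmFO} and the product formula for the Hilbert symbol.
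\end{proof}

\section{Whittaker distributions on the regular orbits}\label{seclocal}

In this section $F$ is a completion of our number field, and groups are identified with their $F$-points. Fix $\kappa\in F^\times$ and put $\psi_\kappa(n)=\psi_0(\kappa(n_{12}+n_{23}))$. We treat two cases at once:
\begin{enumerate}
\item[(I)] $\cX=X$, and $\omega$ is the Weil representation of $G$;
\item[(II)] $\cX=G'$, and $\omega$ is left translation by $G'$ on anti-genuine test functions.
\end{enumerate}
A distribution $\ell$ on $\cX$ is \emph{admissible} if $\ell\circ\omega(n)=\psi_\kappa(n)\ell$ for all $n\in N$ and the following holds. For $F=\CC$, it is an eigendistribution of the holomorphic Casimir operator of $\g$. For $F$ non-archimedean, the functions $g\mapsto\ell(\omega(g)\phi)$ form a representation of finite length.

\subsection{Two criteria for vanishing}

The first criterion is the standard argument of Bruhat (\emph{cf.} \cite[\S6]{BZ1}, \cite[\S2]{Sh}). Over $\CC$ it rests on the filtration by transverse order, together with the fact that a unipotent stabilizer acts unipotently on the symmetric powers of the normal space.

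\begin{lemma}\label{lembruhat}
Let an algebraic group act on a smooth variety, and on its test functions through this action and a multiplier. Let $\ell$ be a distribution that transforms by a character, and whose support near $y$ lies in an invariant submanifold $Y$. Assume that each $x\in Y$ near $y$ is fixed by a unipotent one-parameter subgroup, depending analytically on $x$, on which the multiplier at $x$ differs from the character. Then $y\notin\supp\ell$.
\end{lemma}

The second criterion uses the whole group. In case (I), an element $Z\in\so(V)$ has the Hamiltonian $H_Z(w)=\frac12\langle Zw,w\rangle$. For $Z\in\g$ and $w=\sum v_a\otimes w_a$,
\begin{equation}\label{eqham}
H_Z(w)=\sum_{a<b}\tr(Z[v_a,v_b])\,w_a\wedge w_b .
\end{equation}
Write $w=x+\xi$, and let $H_Z^j$ be the part of degree $j$ in $\xi$. We use the following standard properties of the Schr\"odinger model.
\begin{enumerate}
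\item[(W1)] If $Z$ preserves $V^+$, then up to a modulus factor
$$\omega(\exp sZ)\phi(x)=\psi_0\big(sH_Z^0(x)+O(s^2x^2)\big)\,\phi(\pr\exp(-sZ)x).$$
\item[(W2)] If $Z$ preserves $V^-$, the same formula holds for the Fourier transform $\hat\phi(\xi)$, with $H^2_Z(\xi)$ in place of $H_Z^0(x)$.
\item[(W3)] If $F=\CC$, the holomorphic derivative $d\omega(Z)$ is the symmetrically ordered operator $cH_Z(x,c^{-1}\partial)$, where $c$ is the holomorphic derivative of $\psi_0$ at $0$.
\end{enumerate}

In both cases the diagonal torus acts on $\cX$ near the identity. Let $\Phi$ be an $F$-analytic function near $y\in\cX$. Define $\eta\in\mathfrak t$ by
$$\tr(\eta h)=\frac{d}{ds}\Phi(\exp(-sh)y)\Big|_{s=0},\qquad h\in\mathfrak t .$$
For $i=1,2$ put $s_i=H^2_{f_i}(d\Phi(y))$ in case (I), and $s_i=0$ in case (II). Finally put
$$\Xi=\kappa(f_1+f_2)+\eta+s_1e_1+s_2e_2,\qquad Q_\Phi(y)=\tr\Xi^2=\tr\eta^2+2\kappa(s_1+s_2).$$

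\begin{lemma}\label{lemsymbol}
Let $\ell$ be admissible. If $\Phi$ vanishes on $\supp\ell$ near $y$ and $Q_\Phi(y)\neq0$, then $y\notin\supp\ell$.
\end{lemma}

\begin{proof}
Assume that $y\in\supp\ell$.

First let $F=\CC$. Modulo $\mathfrak t$, the Casimir element is $2e_0f_0+2\sum_{i=1}^3e_if_i$. We have $\ell\circ d\omega(e_i)=c\kappa\ell$ for $i=1,2$, and $\ell\circ d\omega(e_3)=0$. Hence $\ell\circ D=0$ for a holomorphic operator
$$D=2\,d\omega(e_0)d\omega(f_0)+2c\kappa\,d\omega(f_1+f_2)+(\text{terms of order}\le1).$$
Its second order symbol at $d\Phi$ is $Q_\Phi$. As $\ell$ has locally finite order, there is a least $k\ge1$ such that $\Phi^k\ell=0$ near $y$. For a test function $\phi$ supported near $y$,
$$D(\Phi^{k+1}\phi)\equiv k(k+1)\,Q_\Phi\,\Phi^{k-1}\phi\pmod{\Phi^k}.$$
So $\Phi^{k-1}\ell=0$ near $y$, a contradiction.

Now let $F$ be non-archimedean. In case (II) we lift $\exp Z$ to $G'$ as the cube of any lift of $\exp(Z/3)$. This lift commutes with conjugation, and it agrees with the splittings over $N$ and near the identity. Let $\Pi$ be the finite length representation attached to $\ell$. It is generated by its vectors fixed under $\exp\mathfrak k$, for some small lattice $\mathfrak k\subset\g$.

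Let $\g_C$ be the lattice of elements whose entries have absolute value at most $C$, and let $\perp$ denote duals for $\psi_0\circ\tr$. Fix $C$ so large that
\begin{equation}\label{eqC}
|\tr(\Xi')^2|=|\tr\Xi^2|\neq0\qquad\text{for all }\Xi'\in\Xi+\g_C^\perp .
\end{equation}
For $\tau\in F^\times$ large put $d_\tau=\diag(\tau,1,\tau^{-1})$ and
$$J=d_\tau\exp(\tau^{-1}\g_C)d_\tau^{-1},\qquad \chi\big(d_\tau\exp(Z/\tau)d_\tau^{-1}\big)=\psi_0(\tr\Xi Z).$$
Then $\chi$ is a character of the group $J=(J\cap N)(J\cap B^-)$, and it equals $\psi_\kappa$ on $J\cap N$. The group $J\cap B^-$ is generated by the elements
$$\exp(h/\tau),\qquad\exp(uf_i/\tau^2)\ \ (i=1,2),\qquad\exp(uf_3/\tau^3),$$
with $h\in\mathfrak t\cap\g_C$ and $|u|\le C$. On these $\chi$ takes the values $\psi_0(\tr\eta h)$, $\psi_0(us_i)$ and $1$.

Choose $\phi$ with $\ell(\phi)\ne0$, supported in a neighbourhood of $y$ that is small in terms of $C$. Put $\phi_\tau=\psi_0(\tau\Phi)\phi$, so that $\ell(\phi_\tau)=\ell(\phi)$. We claim that $J\cap B^-$ acts on $\phi_\tau$ by $\chi$ when $\tau$ is large. For $\exp(h/\tau)$, and for all the generators in case (II), this follows from the Taylor expansion of $\Phi$. In case (I), the function $\hat\phi_\tau$ is invariant under a fixed lattice. By non-stationary phase it is supported where $\xi/\tau$ is close to $\pm d\Phi(y)$, the sign being fixed by the choice of Fourier transform. Apply (W2) with $s=u/\tau^2$. The substitution moves $\xi$ by $O(1/\tau)$, which has no effect, and the multiplier is $\psi_0(uH^2_{f_i}(\xi/\tau))=\psi_0(us_i)$. For $s=u/\tau^3$ both are trivial. This proves the claim.

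It follows that $\ell$ takes the value $\ell(\phi)\neq 0$ on the $(J,\chi)$-projection of $\phi_\tau$. So $\chi$ occurs in $\Pi$, and it is therefore trivial on the intersection of $J$ with some conjugate of $\exp\mathfrak k$. In other words $\psi_0(\tr\Xi Z)=1$ on $\g_C\cap\tau\Ad(g)\mathfrak k$ for some $g$. By duality,
$$\Xi\in\g_C^\perp+\tau^{-1}\Ad(g)\mathfrak k^\perp .$$
On the second summand $\tr Z^2=O(\tau^{-2})$, uniformly in $g$. This contradicts \eqref{eqC} for large $\tau$.
\end{proof}

\subsection{The case of the covering group}

\begin{proposition}\label{propcover}
Let $\ell\neq0$ be an admissible distribution on $G'$ that transforms by a generic character under right translation by $N$. Then $\ell$ is non-zero on some regular function.
\end{proposition}

\begin{proof}
Suppose not. Choose a Bruhat cell of largest dimension that meets $\supp\ell$, say that of $w$. Near this cell the support is contained in it. As $w$ is not the longest element, there is a simple root $\alpha$ with $w^{-1}\alpha>0$. For $x=ntwn'$ in the cell and $u$ in the root subgroup of $\alpha$,
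$$(nun^{-1})\,x=x\,\big(n'^{-1}(tw)^{-1}u(tw)n'\big).$$
The left and right characters are compatible with this relation only if $w^{-1}\alpha$ is simple and $\alpha(t)$ equals a certain constant $c_0\neq0$. By Lemma \ref{lembruhat} these conditions hold on the support. The support contains a point $y$ above some $tw$. Extend $\alpha(t)-c_0$ from the cell to an analytic function $\Phi$ near $y$. Then $\eta=-c_0\alpha^\vee$ and $Q_\Phi(y)=2c_0^2\neq0$. This contradicts Lemma \ref{lemsymbol}.
\end{proof}

\subsection{The case of the Weil representation}

\begin{proposition}\label{propweil}
Let $\pi$ be an irreducible unitary generic representation of $G$. Let $\ell\neq0$ be an $\SL_2$-invariant tempered distribution on $X$ such that every function $g\mapsto\ell(\omega(g)\phi)$ lies in the $\psi_\kappa$-Whittaker model of $\pi$. Then $\ell$ is non-zero on some regular function.
\end{proposition}

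\begin{proof}
The distribution $\ell$ is admissible. Suppose that it vanishes on $X^{\reg}$.

\emph{Step 1: $\ell$ is supported in $\{p_{13}=0\}$.} On the open set $p_{13}\ne0$ the support lies in the invariant hypersurface $Y=\{p_{23}=0,\ p_{13}\neq0\}$. For $x\in Y$ put
$$Z=e_2+\frac{p_{03}-A_2p_{12}}{A_3p_{13}}\,e_3 .$$
By \eqref{eqfields}, the vector field of $Z$ kills every $p_{ij}$ at $x$. So there is a unique $Z'\in\mathfrak{sl}_2$ such that $(Z,Z')$ fixes $x$. It kills $x_3\neq0$, hence is nilpotent. By (W1) the multiplier of $\exp s(Z,Z')$ at $x$ is $\psi_0(sH_Z^0(x))$. From \eqref{eqham},
$$H^0_{e_2}=-p_{02}/A_2,\qquad H^0_{e_3}=-p_{03}/A_3-p_{12}.$$
On $Y$ we have $p_{02}p_{13}=p_{03}p_{12}$. With \eqref{eqA} this gives
$$-A_3^2\,p_{13}H_Z^0(x)=A_1p_{03}p_{12}+(p_{03}-A_2p_{12})(p_{03}+A_3p_{12})=m^2,\qquad m:=p_{03}+A_1p_{12}.$$
By Lemma \ref{lembruhat}, we have $H_Z^0(x)=\kappa$ on $Y\cap\supp\ell$. Thus the function
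$$\Phi=m^2+\kappa A_3^2\,p_{13}$$
vanishes there, and in particular $m\ne0$ there. (These points form one of the singular families of relevant orbits in \cite{FO1}.)

Let $y$ be such a point. The functions $m$ and $p_{13}$ have weights $\alpha_3$ and $\alpha_1+\alpha_3$. So $\tr(\eta h)=m^2\alpha_2(h)$ and $\tr\eta^2=2m^4$. The covector $\xi=d\Phi(y)$ has
$$\xi_0=-2mx_3,\qquad \xi_1=-2mA_1x_2-\kappa A_3^2x_3,\qquad \xi_2=2mA_1x_1 .$$
By \eqref{eqham}, $s_i=A_i\,\xi_0\wedge\xi_i$. Hence $s_1=0$ and $s_2=4m^2A_3^2p_{13}=-4m^4/\kappa$. We obtain
$$Q_\Phi(y)=2m^4-8m^4\neq0 .$$
By Lemma \ref{lemsymbol}, the support does not meet $Y$.

\emph{Step 2: $\ell=0$.} Identify $\so(V)$ with $\wedge^2V$ and put $E=e_1\wedge e_3$. The element $\exp(sE)$ acts as multiplication by $\psi_0(\pm sp_{13})$. The line $FE$ is stable under a maximal parabolic subgroup $P\supset B$ of $G$.

The conjugates $\Ad(g)E$, $g\in G$, generate the Lie algebra $\so(V)$. Indeed, $\wedge^2V$ is the sum of $\g$ and of two irreducible $G$-modules of dimension ten, generated by $e_1\wedge e_3$ and $e_2\wedge e_3$. The element $E_{21}\wedge E_{23}$ is a conjugate of $E$, and its bracket with $E$ is $\pm e_2\wedge e_3$. So the subalgebra generated is $G$-stable and spans $\so(V)$ together with $\g$. It is therefore a non-zero ideal of a simple Lie algebra.

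If $F$ is non-archimedean, let $\cS_0$ be the span of the functions $\omega(\exp sE)\phi-\phi$. If $F=\CC$, let $\cS_0=p_{13}^k\cS(X)$ with $k$ larger than the order of $\ell$. By Step 1, $\ell$ vanishes on $\cS_0$, and $\cS_0$ is $P$-stable. So for $\phi\in\cS_0$ the Whittaker function $g\mapsto\ell(\omega(g)\phi)$ vanishes on $P$. It then vanishes on $G$, because restriction to the Kirillov model is injective (\emph{cf.} \cite[Theorem 4.9]{BZ2}, \cite[I, \S3]{JS}). This applies to both maximal parabolic subgroups, which are exchanged by the outer automorphism.

Let $F$ be non-archimedean. The subgroup of $\SO(V)$ fixing all the functionals $\ell\circ\omega(g)$, $g\in G$, is closed and normalized by $G$, and it contains $\exp(FE)$. Its Lie algebra is thus $\so(V)$, so it is open. Being normalized by $T$, it contains $N$. As $\psi_\kappa\ne1$, we get $\ell=0$.

Let $F=\CC$, and let $M$ be the module generated by $\ell$ under the holomorphic action of $\so(V)$. For $g\in G$, the $k$-th power of $\Ad(g)E$ kills $\ell$, so $\Ad(g)E$ acts locally nilpotently on $M$. Its exponential then acts on $M$. Hence the set of locally nilpotent elements of $\so(V)$ is stable under the groups $\exp(\CC\Ad(g)E)$. These generate $\SO(V)$, so every root vector of $\so(V)$ is locally nilpotent on $M$. Now $e_1\in\so(V)$ is a sum of three root vectors, which commute because $2\alpha_1$ is not a weight of $\wedge^2V$. So $e_1$ is locally nilpotent on $M$. But it multiplies $\ell$ by $c\kappa\ne0$. Again $\ell=0$, which is a contradiction.
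\end{proof}

\section{The global comparison}

We return to the number field $F$. Let $\pi$ be a cuspidal representation of $G(\A)$ unramified outside $S$. Let $\bc:\HH^S\to\CC$ be its eigencharacter, and let $z_{1,v},z_{2,v},z_{3,v}$ be its Satake eigenvalues. From \cite{JS} we use strong multiplicity one, the bounds $q_v^{-1/2}<|z_{i,v}|<q_v^{1/2}$, and the fact that $L^S(s,\pi\times\pi^\vee)$ converges absolutely for $\operatorname{Re}s>1$ and has a pole at $s=1$.

\subsection{Growth of theta functions}

\begin{proposition}\label{propdecay}
Let $v\notin S$. There is $r\in\HH_v$ with $\bc(r)\ne0$ such that, for every $K_v$-fixed $\theta\in\Theta$, the function $R(r)\theta$ and all its derivatives are rapidly decreasing on $[G]$.
\end{proposition}

\begin{proof}
Let $\lambda$ be one of the cocharacters $(1,0,0)$, $(1,1,0)$, $(1,0,-1)$ of $T$. It defines a parabolic subgroup $P_\lambda$ of $G$, and a parabolic subgroup of $\SO(V)$ whose unipotent radical we call $U_\lambda$. In $\SO_8$ these cocharacters are conjugate to $(1,1,0,0)$, $(1,1,0,0)$, $(2,1,1,0)$. Half the sum of the positive roots takes on them the values $5,5,9$ in $\SO_8$ and $1,1,2$ in $G$. Their pairings with the Weyl conjugates of $(2,1,1,0)$ are integers of absolute value at most $3,3,6$. So the eigenvalues of $\lambda(\varpi)$ on $(\Theta_v)_{U_\lambda}\otimes\delta_{P_\lambda}^{-1/2}$ are of the form $q^{-k}$ with $1\le k\le13$. This Jacquet module has finite length, so it is killed by $\prod_k(\lambda(\varpi)-q^{-k})^n$ for some $n$.

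Let $r\in\HH_v$ have the Satake transform
$$\prod_{\mu}\prod_{k=1}^{13}(z^\mu-q^{-k})^n,$$
where $\mu$ runs over the Weyl conjugates of the three cocharacters. At the parameter of $\pi_v$ we have $|z^\mu|>q^{-1}$, so $\bc(r)\ne0$.

The map sending $\theta$ to the function $g\mapsto(\text{class of }R(g)\theta)$ is a $G(F_v)$-map from $\Theta$ to the representation induced from the $P_\lambda(F_v)$-module $\Theta_{U_\lambda(F_v)}$. On the $K_v$-fixed vectors of the latter, $r$ acts through its constant term along $P_\lambda$, hence by zero. Thus the constant term of $\theta_1=R(r)\theta$ along each $U_\lambda$ vanishes on $G(\A)$.

A Siegel set of $G$ consists of elements $ag$, with $g$ in a compact set and $a$ in the positive real torus, where $a_i:=\alpha_i(a)\ge1$ for $i=1,2$. The non-zero weights of $T$ on $\so(V)$ are, up to sign,
$$\alpha_1,\quad\alpha_2,\quad\alpha_1+\alpha_2,\quad2\alpha_1+\alpha_2,\quad\alpha_1+2\alpha_2,\quad\alpha_1-\alpha_2 .$$
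Take the first cocharacter if $a_2\le a_1^{1/2}$, the second if $a_1\le a_2^{1/2}$, and the third otherwise. Then every weight of $U_\lambda$ is at least $\max(a_1,a_2)^{1/2}$ at $a$. By the usual approximation by constant terms (\emph{cf.} \cite[I.2]{MW}), $\theta_1(ag)$ decays faster than any power of $\max(a_1,a_2)$. The derivatives of $\theta_1$ are functions of the same kind.
\end{proof}

\subsection{Hecke eigenspaces}

Let $E_\bc$ and $E'_\bc$ be the orthogonal projections onto the $\bc$-eigenspaces of $\HH^S$ in $L^2([G])^{K^S}$ and in the genuine part of $L^2([G'])^{K'^S}$. Here $\HH^S$ acts on the second space through $\Sh$. By \cite[VI]{MW}, the continuous spectrum of either group is a sum of direct integrals for Lebesgue measure, and in each of them the Satake parameter at a given place takes any value only countably often. So both eigenspaces lie in the discrete spectrum. In particular the image of $E_\bc$ is $\pi^{K^S}$.

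\begin{proposition}\label{propfinite}
The image of $E'_\bc$ is a finite sum of spaces $(\pi')^{K'^S}$ with $\pi'$ cuspidal.
\end{proposition}

\begin{proof}
Suppose that a non-cuspidal discrete $\pi'$ contributes. By the criterion for square integrability \cite[I.4.11]{MW}, it has an exponent with non-zero real part along a proper standard parabolic subgroup. The split centre of the Levi subgroup is generated by the image of $y_1$, of $y_3$, or of both. Hence there is $\delta\neq0$ such that, for almost every $v$, some $z_{i,v}$ has absolute value $q_v^{\delta}$. As $\pi_v$ is unitary, the three absolute values are $q_v^{\delta},1,q_v^{-\delta}$. Then $\sum_v|z_{1,v}+z_{2,v}+z_{3,v}|^2q_v^{-s}$ diverges for some $s>1$, which is impossible.

Cuspidal multiplicities are finite. A representation unramified outside $S$ has finitely many possible central characters. An irreducible representation of $G'(F_v)$ has finitely many conjugates under $\GL_3(F_v)$. So the proposition follows from the next lemma.
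\end{proof}

\begin{lemma}
Let $\pi'_1$ and $\pi'_2$ be cuspidal representations with the same central character that both lift to $\pi$. Then $\pi'_{2,v}$ is a $\GL_3(F_v)$-conjugate of $\pi'_{1,v}$ for every $v$.
\end{lemma}

\begin{proof}
We work in the cubic cover of $\SL_6$, and a tilde denotes a preimage. Let $M$ be the Levi subgroup of matrices $\diag(m_1,m_2)$ with blocks of size three. Put $\zeta(t)=\diag(tI_3,t^{-1}I_3)$ and
$$M_0=(\SL_3\times\SL_3)(\A)\,\zeta(\A^\times)=\{m\in M(\A):\det m_1\in\A^{\times3}\}.$$
By \eqref{eqcocycle}, $\s\circ\zeta$ is a homomorphism. Its image commutes with both blocks, and $\s(\zeta(t^3))$ is central in $\wt M(\A)$. Take non-zero automorphic forms $\varphi_i\in\pi'_i$. As the central characters agree, the formula
$$\varphi_0\big(g_1g_2\,\s(\zeta(t))\big)=\varphi_1(g_1)\varphi_2(g_2)$$
defines a function on $\wt M_0$. It is left invariant under $M(F)\cap M_0$, because $F^\times\cap\A^{\times3}=F^{\times3}$.

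Let $S'\supset S$ be so large that its finite places generate the class group and that the $\varphi_i$ are unramified outside it. Let $K=\prod K_v$ be a compact open subgroup of the finite adelic points of $M$, equal to $M(\fo)$ outside $S'$ and small inside $S'$. Lift it to the cover. Then $\varphi_0$ is right invariant under $K\cap M_0$. Moreover $K\cap M(F)M_0\subset M_0$. Indeed, let $a\in F^\times$ be a cube at the places of $S'$ and have valuation divisible by $3$ elsewhere. Then $F(a^{1/3})/F$ is unramified everywhere and split at $S'$, so it is trivial.

We may therefore extend $\varphi_0$ to the open subgroup $M(F)\wt M_0K$ by invariance, and then to $\wt M(\A)$ by zero. The result is a cusp form invariant under $\s(\zeta(\A^{\times3}))$. Decomposing it, we find a cuspidal representation $\Sigma$ of $\wt M(\A)$, trivial on that subgroup, whose restriction to $\wt M_0$ has the quotient $\pi'_1\otimes\pi'_2\otimes1$.

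Let $M(s)$ be the global intertwining operator on the representation induced from $\Sigma\otimes|\det m_1/\det m_2|^{s/2}$. Let $\gamma_{ij}$ be the coroot of the entry $(i,3+j)$. Then $3\gamma_{ij}=(y_i,0)-(0,y_j)+\zeta$. By \eqref{eqcocycle} and $(\varpi,\varpi)=1$, the same relation holds multiplicatively for the lifts by $\s$ of the values at $\varpi$. Compare Jacquet modules along the maximal unipotent subgroup of $M$, which lies in $M_0$. For almost every $v$ we find that $\Sigma_v$ lies in a principal series whose inducing character takes the value $z_{i,v}/z_{j,v}$ at $\s(\gamma_{ij}(\varpi^3))$. By the Gindikin--Karpelevich formula for covers (\emph{cf.} \cite{KP,Ga}), after enlarging $S'$, the places outside $S'$ contribute to $M(s)$ the factor
$$\frac{L^{S'}(3s,\pi\times\pi^\vee)}{L^{S'}(3s+1,\pi\times\pi^\vee)} .$$
This has a pole at $s=1/3$. An unnormalized local intertwining operator vanishes at no value of $s$, as one sees on sections supported in the open cell. So $M(s)$ has a pole at $s=1/3$.

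Let $w$ exchange the two blocks. If $w\Sigma\not\simeq\Sigma$, the cross terms in the Maass--Selberg relation vanish, and $M(s)$ is holomorphic for $\operatorname{Re}s>0$ (\emph{cf.} \cite[IV.3.12]{MW}). Hence $w\Sigma\simeq\Sigma$. By Clifford theory, the restriction of $\Sigma_v$ to the $i$-th copy of $G'(F_v)$ is a sum of $\GL_3(F_v)$-conjugates of $\pi'_{i,v}$. The lemma follows.
\end{proof}

\subsection{Proof of the main theorem}\label{ssproof}

For $\theta\in\Theta$ let $\theta^\pi\in\pi$ be defined by $\langle\theta^\pi,\varphi\rangle=\int_{[G]}\theta\bar\varphi$ for all smooth $\varphi\in\pi$. If $\theta$ is $K^S$-fixed and $r$ is as in Proposition \ref{propdecay}, then
$$\theta^\pi=\bc(r)^{-1}E_\bc R(r)\theta .$$
So $\theta^\pi$ exists and is a smooth vector. The map $\phi\mapsto\theta_\phi^\pi$ is $G(\A)$-equivariant and $\SL_2(\A)$-invariant. It is continuous in the archimedean components by the closed graph theorem. As $\Theta$ is stable under complex conjugation, this map is non-zero exactly when $\pi$ is distinguished. Put
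$$\ell(\phi)=\cW(\theta_\phi^\pi),\qquad \ell'(f')=\cW'(E'_\bc P_{f'}).$$

\begin{lemma}\label{lematom}
For $\phi$ and $f'$ as in Corollary \ref{corgeom}, we have $\ell(\phi)=\ell'(f')$.
\end{lemma}

\begin{proof}
The function $\varphi=R(r)\theta_\phi$ is a smooth vector of $L^2([G])^{K^S}$. By the theorem of Dixmier--Malliavin it is a finite sum $\sum R(u_i)\varphi_i$, with $u_i\in C_c^\infty(G(F_S))$. Each functional $\cW\circ R(u_i)$ is bounded on $L^2$. The spectral theorem for the commutative $*$-algebra $\HH^S$ thus gives a finite complex measure $\mu$, on a compact set of $*$-characters $\bc'$ of $\HH^S$, such that
$$\cW(R(h)\varphi)=\int\bc'(h)\,d\mu(\bc'),\qquad \mu(\{\bc\})=\cW(E_\bc\varphi)=\bc(r)\ell(\phi).$$
In the same way $R(\Sh r)P_{f'}$ gives a measure $\mu'$ with $\mu'(\{\bc\})=\bc(r)\ell'(f')$. By Corollary \ref{corgeom} applied to $h*r$, the two measures agree on $\HH^S$. They are equal by the Stone--Weierstrass theorem.
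\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Assume that $\pi$ is distinguished. Some pure tensor $\phi$ has $\theta_\phi^\pi\neq0$. After a translation by $G(\A)$ we have $\ell(\phi)\ne0$. Enlarge $S$ so that $\phi_v=\phi_v^\circ$ outside $S$. For $v\in S$, fix the other components and regard $\ell$ as a distribution in $\phi_v$. It satisfies the hypotheses of Proposition \ref{propweil}. So we can make the components in $S$ regular, one after another, while keeping $\ell(\phi)\ne0$. Choose a matching regular $f'$. By Lemma \ref{lematom}, $\cW'$ is non-zero on the image of $E'_\bc$. By Proposition \ref{propfinite}, some $\psi$-generic cuspidal representation lifts to $\pi$.

Conversely, let a $\psi$-generic cuspidal $\pi'$ lift to $\pi$. For $S$ large, $\cW'$ is non-zero on the smooth vectors in the image of $E'_\bc$. By \eqref{eqpoincare}, $\varphi'=E'_\bc P_{f_1'}$ is non-zero for some test function $f_1'$ on $G'(F_S)$. Then
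$$\ell'(f_1'^**f_1')=\cW'(R(f_1'^*)\varphi')=\langle\varphi',\varphi'\rangle\neq0 .$$
So $\ell'$ is non-zero on some pure tensor. By Proposition \ref{propfinite}, it is admissible in each variable $f'_v$, $v\in S$. Indeed the image of $E'_\bc$ has finite length, and at a complex place its constituents with a given central character are isomorphic. If several central characters, and hence several Casimir eigenvalues, occur at a complex place, we first compose with a polynomial in the Casimir operator to select a non-zero eigendistribution. This operation preserves regular functions. By Proposition \ref{propcover}, applied at one place after another, there is a regular $f'$ with $\ell'(f')\ne0$. A matching $\phi$ has $\ell(\phi)\ne0$ by Lemma \ref{lematom}. So $\pi$ is distinguished.
\end{proof}

Corollary \ref{cormain} follows from Theorem \ref{thmmain} and Lemma \ref{lemtwist}.

\section{Shimura lifts with vanishing period}\label{seccounter}

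\subsection{A calculation over the residue field}

Let $k$ be a finite field of characteristic $p>3$ and order $q\equiv1\pmod 3$. Choose a non-cube $u\in k^\times$ and put $k_3=k(u^{1/3})$. The elliptic torus $T_3=k_3^\times/k^\times\subset G(k)$ is cyclic of order $d=q^2+q+1$. The class $t_0$ of $u^{1/3}$ has order three.

A character $\beta$ of $T_3$ with $\beta^3\ne1$ defines an irreducible cuspidal representation $\sigma_\beta$ of $G(k)$. By \cite{Gr}, its character takes the values $(q-1)(q^2-1)$, $1-q$, $1$ on the trivial, minimal and regular unipotent classes. It equals $\beta(t)+\beta(t^q)+\beta(t^{q^2})$ at $t\in T_3\setminus\{1\}$, and it vanishes on the other classes. Let $\Theta_k$ be the space of $\SL_2(k)$-invariants in the Weil representation attached to $\WW(k)$.

\begin{lemma}\label{lemfinite}
The multiplicity of $\sigma_\beta$ in $\Theta_k$ is $1+\beta(t_0)+\beta(t_0)^2$.
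\end{lemma}

\begin{proof}
Write the character of $\Theta_k$ as $1+\Psi$. Its value at $g$ is the average of $\tr\omega(g,h)$ over $h\in\SL_2(k)$. Let $\nu(g)$ be the number of isotropic vectors in $V^g$. In the model $\CC[V(k)]$, the traces over one unipotent subgroup of order $q$ add up to $q\,\nu(g)$. So the $q^2$ unipotent elements contribute $(q+1)q\,\nu(g)-q|V^g|$, and
$$\Psi(g)=\frac{(q+1)\nu(g)-|V^g|-q}{q^2-1}+\frac1{|\SL_2(k)|}\sum_{h\text{ not unipotent}}(\tr\omega(g,h)-1).$$
Suppose that $g$ preserves a maximal isotropic subspace $V_1$. In the corresponding Schr\"odinger model, $\tr\omega(g,h)=1$ whenever $g\otimes h$ fixes no non-zero vector of $(V/V_1)\otimes W$. So the last sum vanishes for unipotent $g$.

Let $t\in T_3\setminus\{1\}$. Write $\operatorname{End}_k(k_3)=k_3\oplus k_3\mathrm{Fr}\oplus k_3\mathrm{Fr}^2$. Then $V$ is the sum of the $T_3$-stable isotropic spaces $ku^{1/3}\oplus k_3\mathrm{Fr}$ and $ku^{2/3}\oplus k_3\mathrm{Fr}^2$. On $k_3\mathrm{Fr}^2$ the element $t$ acts as multiplication by $t/t^{q^2}$. This scalar has degree three over $k$ unless $t=t_0^{\pm1}$, when it is a primitive cube root of unity. So the last sum vanishes unless $t=t_0^{\pm1}$. In that case the $q(q+1)$ elements $h$ with eigenvalues $\rho,\rho^2$ have trace $q^3$, and the last term equals $d$. We obtain the following values.
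$$\begin{array}{c|ccccc}
g&1&\text{minimal}&\text{regular}&t\notin\langle t_0\rangle&t_0^{\pm1}\\\hline
|V^g|&q^8&q^4&q^2&q^2&q^2\\
\nu(g)&q^7+q^4-q^3&q^3&q^2&2q-1&2q-1\\
\Psi(g)&q(q^2+1)^2&q&q&1&1+d
\end{array}$$
The minimal and regular unipotent elements have centralizers of orders $q^3(q-1)^2$ and $q^2(q-1)$ in $\GL_3(k)$. Computing the inner product on that group, we find
$$\langle\sigma_\beta,\Psi\rangle=\frac{(q^2+1)^2}{q^2d}-\frac1{q^2}+\frac1q-\frac1d+\beta(t_0)+\beta(t_0)^{-1}.$$
The first four terms add up to $1$.
\end{proof}

\subsection{Depth zero supercuspidal representations}\label{ssdescent}

Put $\GG=G\times\SL_2$ and let $\TT$ be its diagonal torus. We view an element $w\in\WW$ as a pair $(X_1,X_2)$ of traceless matrices. By \eqref{eqham}, its moment for $G$ is $[X_1,X_2]$. Its moment for $\SL_2$ is given by the matrix $(\tr X_iX_j)$.

\begin{lemma}\label{lemnull}
Over an algebraically closed field of characteristic zero or of sufficiently large characteristic, assume that $\tr X_iX_j=0$ for all $i,j$ and that $[X_1,X_2]$ is nilpotent. Then $w$ is unstable for $\GG$.
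\end{lemma}

\begin{proof}
In characteristic zero we use \cite[Theorem 1.2]{ADS}. The $G$-invariants of $w$ are generated by the $\tr X_iX_j$, by the coefficients of the binary cubic form $\tr(aX_1+bX_2)^3$, and by $\tr[X_1,X_2]^2$ and $\tr[X_1,X_2]^3$. When the $\tr X_iX_j$ vanish, the defining relation expresses the discriminant of the cubic form as a linear combination of $(\tr[X_1,X_2]^2)^3$ and $(\tr[X_1,X_2]^3)^2$. Under our hypothesis the cubic form therefore has discriminant zero, so it is unstable for $\SL_2$, and the other generators vanish. Hence $w$ is unstable.

By the Hilbert--Mumford criterion, being unstable means being conjugate into one of finitely many subspaces defined over $\ZZ$. So the assertion is of first order, and it holds in all large characteristics.
\end{proof}

Let $v$ be a finite place with residue field $k$. Let $\pi_\beta$ be the irreducible supercuspidal representation of $G(F_v)$ compactly induced from the inflation of $\sigma_\beta$ to $G(\fo)$. Since $\Theta$ is independent of $\psi_0$, we may and do assume that $\psi_0$ has conductor $\fp$ at $v$.

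\begin{proposition}\label{propvanish}
Assume that $p$ is larger than an absolute constant. If there is a non-zero $G(F_v)$-equivariant and $\SL_2(F_v)$-invariant map $L:\cS(X(F_v))\to\pi_\beta$, then $\beta(t_0)=1$.
\end{proposition}

\begin{proof}
For $z=(z_1,z_2)\in X_*(\TT)\otimes\RR$ and $t\in\RR$, put
$$\Lambda_{z,t}=\bigoplus_\chi\fp^{\lceil t-\chi(z)\rceil}\,\WW_\chi(\fo),\qquad\Lambda_{z,t+}=\bigcup_{t'>t}\Lambda_{z,t'},$$
where $\chi$ runs over the weights of $\TT$. The dual lattice of $\Lambda_{z,t}$ is $\Lambda_{z,(-t)+}$. Let $\GG_{z,t}$ be the Moy--Prasad subgroups, and let $\mathbf h(w)$ be the Heisenberg operators. For $t\ge0$ let $\cS_{z,t}$ be the space of vectors fixed by $\mathbf h(\Lambda_{z,t+})$.

We recall the generalized lattice model (\emph{cf.} \cite{Pa,LMS}). The space $\cS_{z,0}$ is the Weil representation attached to $\Lambda_{z,0}/\Lambda_{z,0+}$, and $\GG_{z,0+}$ acts trivially on it. The space $\cS_{z,t}$ is spanned by the vectors $\mathbf h(w)\phi$ with $w\in\Lambda_{z,-t}$ and $\phi\in\cS_{z,0}$. For $t>0$ and $g\in\GG_{z,2t}$ we have $gw-w\in\Lambda_{z,0+}$, and therefore
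\begin{equation}\label{eqlattice}
\omega(g)\mathbf h(w)\phi=\mathbf h(gw)\phi=\psi_0\big(\pm\tfrac12\langle gw,w\rangle\big)\,\mathbf h(w)\phi .
\end{equation}

Consider the set of pairs $(z,t)$ with $t\ge0$ and $L(\cS_{z,t})\neq0$. It is non-empty and invariant under $X_*(\TT)$. It is closed, since $\cS_{z',t'}\subset\cS_{z,t}$ for $(z',t')$ near $(z,t)$. It is a union of faces of the arrangement formed by the hyperplanes $t-\chi(z)\in\ZZ$ and $t=0$, and these faces are bounded. So the minimum of $t$ is attained at a vertex $(z,t)$. Its coordinates have a common denominator $m$ that is an absolute constant, and we assume $p>m$.

Suppose that $t>0$. Choose $w$ and $\phi$ as above with $L(\mathbf h(w)\phi)\ne0$. Identify $\Lambda_{z,-t}/\Lambda_{z,(-t)+}$ with the sum of the $\WW_\chi(k)$ for which $\chi(z)+t\in\ZZ$, and let $\bar w\in\WW(k)$ be the image of $w$. The character \eqref{eqlattice} of $\GG_{z,2t}/\GG_{z,2t+}$ is given by the moments of $\bar w$. The moment for $\SL_2$ is zero, since $L$ is invariant. The moment for $G$ is nilpotent, since a representation of depth zero contains no non-degenerate character of positive depth \cite[Theorem 5.2]{MP}. By Lemma \ref{lemnull}, $\bar w$ is unstable for $\GG(\bar k)$.

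Let $\delta\in\TT(\bar k)$ be the value of the cocharacter $mz$ at a primitive $m$-th root of unity. The reductive quotient $\GG_z$ of the parahoric subgroup at $z$ is the connected centralizer of $\delta$. The element $\delta$ multiplies $\bar w$ by a scalar. So it normalizes Kempf's optimal parabolic subgroup of $\bar w$, and thus lies in a maximal torus of it. Every such torus contains an optimal cocharacter \cite[Theorem 3.4]{Ke}. Hence $\bar w$ is unstable for $\GG_z$. By \cite[Theorem 4.2]{Ke} it is destabilized by a cocharacter $\lambda$ of $\GG_z$ defined over $k$. After applying an element of the parahoric subgroup, we may assume that $\lambda\in X_*(\TT)$.

Put $z'=z+\varepsilon\lambda$ with $\varepsilon>0$ small. Then $w\in\Lambda_{z',(-t)+}$ and $\Lambda_{z',t}\subset\Lambda_{z,t}\subset\Lambda_{z,0+}$. So $\mathbf h(w)\phi$ is fixed by $\mathbf h(\Lambda_{z',t})$, and it lies in $\cS_{z',t'}$ for some $t'<t$. This contradicts the minimality of $t$.

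Thus $t=0$, and $\pi_\beta$ has non-zero vectors fixed by $G_{z_1,0+}$. As $\sigma_\beta$ is cuspidal, $z_1$ is a vertex, and after a translation $z_1=0$. The space of these fixed vectors is $\sigma_\beta$, which is therefore a quotient of $\cS_{z,0}$. The weights of $W$ take the values $\pm z_2$. If $z_2\notin\ZZ$, then $\Lambda_{z,0}=\Lambda_{z,0+}$ and $\cS_{z,0}$ is a line, which is impossible. So we may take $z=0$. Then $\sigma_\beta$ occurs in $\Theta_k$, and Lemma \ref{lemfinite} gives $\beta(t_0)=1$.
\end{proof}

\subsection{Construction of the counterexamples}

\begin{proof}[Proof of Theorem \ref{thmcounter}]
Let $v$ be a finite place of large residual characteristic. Choose $\beta$ with $\beta(t_0)=1$ and $\beta^3\ne1$, which is possible as $d/3>3$. We first construct a distinguished $\pi$ with $\pi_v\simeq\pi_\beta$.

Realize $\Theta_k$ as the space of $\SL_2(k)$-invariant functions on $X(k)$, and regard elements of $X$ as $4\times2$ matrices. By Lemma \ref{lemfinite}, the $\sigma_\beta$-isotypic part has dimension $3(q-1)(q^2-1)$. This exceeds the number $q^3+q^2+q+2$ of orbits of rank at most one. So the isotypic part contains a function that is non-zero at a point of rank two. Inflate this function to $\phi_v\in\cS(X(F_v))$, supported on $X(\fo)$. Choose $x\in X(F)$ that is integral at $v$ and reduces to that point.

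Let $U=\exp(\wedge^2V^+)\subset\SO(V)$. The rational points with the same coordinates $p_{ij}$ as $x$ form one free $\SL_2(F)$-orbit. So for $\phi=\phi_v\otimes\phi^v$, the integral $\int_{\SL_2(\A)}\phi(hx)\,dh$ is a Fourier coefficient of $\theta_\phi$ along $U$. At $v$ we have $hx\in X(\fo)$ only for $h\in\SL_2(\fo)$, so the local factor there is non-zero. For a suitable $\phi^v$, the function $\theta_\phi$ is thus non-zero on $U(\A)$. By strong approximation it is non-zero at an element of $U(\A)$ with trivial component at $v$. Translating $\phi^v$, we may assume that $\theta_\phi(1)\ne0$.

The restriction of $\theta_\phi$ to $[G]$ generates under $G(F_v)$ a sum of copies of $\pi_\beta$. So its constant terms vanish, and it is a non-zero rapidly decreasing cuspidal function. It has a non-zero projection to some cuspidal $\pi$. This $\pi$ is distinguished, and $\pi_v\simeq\pi_\beta$. By Theorem \ref{thmmain}, it is a Shimura lift.

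Choose $a\in F^\times$ of valuation one at $v$, and let $\chi=(a,\cdot)$. By Lemma \ref{lemtwist}, $\pi\otimes\chi$ is a Shimura lift. Its component at $v$ is $\pi_{\beta'}$ with $\beta'=\beta\cdot(\chi_v\circ\mathrm N_{k_3/k})$. As $\chi_v$ is ramified and $u$ is not a cube, $\beta'(t_0)=\chi_v(u)\neq1$. If $\pi\otimes\chi$ were distinguished, the map $\phi\mapsto\theta_\phi^{\pi\otimes\chi}$ would give a non-zero local map to $\pi_{\beta'}$, which Proposition \ref{propvanish} forbids. So $\pi\otimes\chi$ is not distinguished. It is ramified at $v$, and varying $v$ gives infinitely many examples.
\end{proof}

\begin{thebibliography}{GRS2}

\bibitem[AGK]{AGK} A.~Aizenbud, D.~Gourevitch and A.~Kemarsky, \emph{Vanishing of certain equivariant distributions on $p$-adic spherical spaces, and non-vanishing of spherical Bessel functions}, arXiv:1404.3383.

\bibitem[AGS]{AGS} A.~Aizenbud, D.~Gourevitch and E.~Sayag, \emph{$\mathfrak z$-finite distributions on $p$-adic groups}, arXiv:1405.2540.

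\bibitem[ADS]{ADS} H.~Aslaksen, V.~Drensky and L.~Sadikova, \emph{Defining relations of invariants of two $3\times3$ matrices}, J. Algebra 298 (2006); arXiv:math/0405389.

\bibitem[BLS]{BLS} W.~Banks, J.~Levy and M.~Sepanski, \emph{Block-compatible metaplectic cocycles}, J. Reine Angew. Math. 507 (1999).

\bibitem[BZ1]{BZ1} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[BZ2]{BZ2} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem[BFG]{BFG} D.~Bump, S.~Friedberg and D.~Ginzburg, \emph{On the cubic Shimura lift for $PGL_3$}, Israel J. Math. 126 (2001).

\bibitem[FK]{FK} Y.~Flicker and D.~Kazhdan, \emph{Metaplectic correspondence}, Publ. Math. IH\'ES 64 (1986).

\bibitem[FO1]{FO1} S.~Friedberg and O.~Offen, \emph{On the cubic Shimura lift to $PGL(3)$: the fundamental lemma}, J. Eur. Math. Soc. 28 (2026), 1695--1769; arXiv:2202.01247.

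\bibitem[FO2]{FO2} S.~Friedberg and O.~Offen, \emph{On the cubic Shimura lift to $PGL(3)$: Hecke correspondences}, arXiv:2507.06963.

\bibitem[Ga]{Ga} F.~Gao, \emph{The Langlands--Shahidi $L$-functions for Brylinski--Deligne extensions}, Amer. J. Math. 140 (2018).

\bibitem[GRS1]{GRS1} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{Cubic correspondences arising from $G_2$}, Amer. J. Math. 119 (1997).

\bibitem[GRS2]{GRS2} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{On the automorphic theta representation for simply laced groups}, Israel J. Math. 100 (1997).

\bibitem[Gr]{Gr} J.~A.~Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. 80 (1955).

\bibitem[Ho]{Ho} R.~Howe, \emph{The Fourier transform and germs of characters}, Math. Ann. 208 (1974).

\bibitem[Ja]{Ja} H.~Jacquet, \emph{On the nonvanishing of some $L$-functions}, Proc. Indian Acad. Sci. Math. Sci. 97 (1987).

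\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem[KP]{KP} D.~Kazhdan and S.~J.~Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).

\bibitem[Ke]{Ke} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[KR]{KR} S.~Kudla and S.~Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).

\bibitem[La]{La} R.~P.~Langlands, \emph{Base change for $GL(2)$}, Ann. of Math. Studies 96, 1980.

\bibitem[LV]{LV} E.~Lindenstrauss and A.~Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).

\bibitem[LMS]{LMS} H.~Y.~Loke, J.-J.~Ma and G.~Savin, \emph{Local theta correspondences between epipelagic supercuspidal representations}, arXiv:1501.07069.

\bibitem[MR]{MR} Z.~Mao and S.~Rallis, \emph{On a cubic lifting}, Israel J. Math. (1999).

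\bibitem[MW]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).

\bibitem[Pa]{Pa} S.-Y.~Pan, \emph{Depth preservation in local theta correspondence}, Duke Math. J. 113 (2002).

\bibitem[Ro]{Ro} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, 1975.

\bibitem[Sh]{Sh} J.~Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).

\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{Correspondance de Shimura}, J. Math. Pures Appl. 59 (1980).

\end{thebibliography}

\end{document}
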